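\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem,booktabs}
\usepackage[hmargin=26mm,vmargin=27mm]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=\upshape(\alph*),itemsep=0.1cm}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Notation}[equation]{Notation}
\newtheorem{Example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\K}{\mathbb{K}}\newcommand{\kk}{\Bbbk}
\newcommand{\W}{\mathscr{W}}\newcommand{\E}{\mathcal{E}}\newcommand{\LL}{\mathcal{L}}
\newcommand{\Fl}{\mathsf{F}}\newcommand{\Sy}{\mathfrak{S}}
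\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pol}{Pol}

\begin{document}
\title[Real and quaternionic geometry of KLR algebras]{Real and quaternionic geometry of KLR and weighted KLRW algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
KLR algebras of symmetric type are Ext algebras of sheaves on spaces of complex quiver representations. We extend this theorem to non-symmetric types by placing complex vector spaces at the short simple roots and quaternionic vector spaces at the long ones. This realizes the KLR and weighted KLRW algebras of all doubly laced Kac--Moody types as Ext algebras, over any field. In particular, it covers the finite and affine types $B$, $C$ and $F$. As applications we classify the simple modules by sheaves and, in finite type, we prove that the graded decomposition numbers are the stalks of parity sheaves. We also show that these algebras miss the canonical basis exactly when the decomposition theorem fails for certain real algebraic maps, and we compute such a failure in type $C_4$.
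\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{KLR algebras} of Khovanov--Lauda \cite{KL1}, \cite{KL2} and Rouquier \cite{Ro} are defined by generators and relations for every symmetrizable Cartan matrix. So are Webster's \emph{KLRW algebras} \cite{We2} and \emph{weighted KLRW algebras} \cite{We1}. For symmetric Cartan matrices there is a second description. Varagnolo--Vasserot \cite{VV} and Rouquier \cite{Ro} identified the KLR algebras with the Ext algebras of Lusztig's sheaves on spaces of complex quiver representations, and Webster \cite{We1} did the same in the weighted case. This is how one knows that the projective modules give the canonical basis in characteristic zero. It also expresses decomposition numbers as stalks of intersection cohomology sheaves \cite{Kat} or, in positive characteristic, of parity sheaves \cite{Mak1}.

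To our knowledge, there has been no such description in non-symmetric types. Folding \cite{Lu}, \cite{McN2} constructs the quantum group from a symmetric quiver with an automorphism, but it uses the KLR algebra of the symmetric quiver. It produces the canonical basis, which in general is not the basis given by the non-symmetric KLR algebra. Quivers with multiplicities give the crystal \cite{HJV}. The gap is visible in the work of Mathas--Tubbenhauer \cite{MT}, who study the weighted KLRW algebras of types $A$ and $C$ side by side, but classify the simple modules only in type $A$. Type $C$ also matters outside of categorification, since it governs the half-integer blocks of category $\mathcal{O}$ for the queer Lie superalgebras \cite{BD}.

The obstacle is the polynomial $u-v^2$ attached to a double edge. It is not a product of linear forms, so it is not the Euler class of a representation of a complex torus. Our starting point is that it is the Euler class of the representation $\Hom_\C(\C,\HH)$ of $\mathrm{U}(1)\times\mathrm{Sp}(1)$. We therefore replace complex representations of quivers by representations of species over $\R$, in the sense of Dlab--Ringel \cite{DR}. This leads to the following results.

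\begin{enumerate}[label=\upshape(\Alph*)]
\item Suppose that the symmetrizer has entries in $\{1,2\}$. Then, over any field, every weighted KLRW algebra is an Ext algebra of constructible sheaves on a space of complex and quaternionic quiver representations; Theorem~\ref{T:Main}. In characteristic $2$ we can add real vertices, and the entries may lie in $\{1,2,4\}$.

\item The graded simple modules of these algebras, and of their cyclotomic quotients, are classified by indecomposable sheaves; Corollary~\ref{C:Simples}. This includes affine type $C$, for all weightings.

\item In the finite types $B$, $C$ and $F_4$ these sheaves are parity sheaves, and their stalks are the graded decomposition numbers of the KLR algebra; Theorem~\ref{T:Finite}. This is a character formula of Kazhdan--Lusztig type for all simple modules, valid in every characteristic.

\item In these types an indecomposable projective module gives a canonical basis vector, up to sign, exactly when its parity sheaf is an intersection cohomology sheaf. Our maps are only real algebraic, so the decomposition theorem can fail even in characteristic zero. Proposition~\ref{P:C4} exhibits an isolated singularity in type $C_4$ where it fails over every field.
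\end{enumerate}

When all vertices are complex, (A) is the theorem of \cite{VV}, \cite{Ro} and \cite{We1}. Like these papers, we use the polynomial module and the Bruhat decomposition. The proof of (C) uses the formalism of \cite{JMW} and a stratification that appears for complex quivers in \cite{CEFR} and \cite{Mak2}. We treat the indecomposable representations by a depth argument that is uniform in the type. Sheaves on quaternionic flag manifolds were used in another setting in \cite{CMNO}.

\subsection{Future directions}

\begin{enumerate}[label=$\bullet$]
\item Our results do not cover triple edges. Remark~\ref{R:Triple} shows that the restriction is forced if one wants a realization over $\Z$, or over all fields. It leaves open a homotopy theoretic realization in characteristic zero.

\item We prove parity vanishing only in finite type. In affine type there are infinitely many orbits, and it would be interesting to describe the sheaves of Corollary~\ref{C:Simples} explicitly.

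\item The cell modules of the cyclotomic algebras of type $C$ in \cite{MT} are indexed by multipartitions. We do not know a geometric construction of these modules.
\end{enumerate}

\section{Weighted KLRW algebras}

This section fixes the data that we use and recalls the weighted KLRW algebras through their polynomial modules.

\subsection{Quivers over $\R$, $\C$ and $\HH$}

Fix the usual inclusions $\R\subset\C\subset\HH$. Vector spaces over these algebras are right vector spaces. Dimensions of manifolds, and of Hom spaces between quiver representations, are real dimensions.

\begin{Definition}
A \emph{real quiver} is a finite quiver $\Gamma$ without loops, together with a division algebra $\K_i\in\{\R,\C,\HH\}$ for each $i$ in its vertex set $I$. Let $m_i=\dim_\R\K_i$. For an edge $\epsilon\colon i\to j$ set
\[
\K_\epsilon=\K_i\cap\K_j,\qquad m_\epsilon=\max(m_i,m_j),\qquad
Q_\epsilon(u,v)=u^{m_\epsilon/m_i}-v^{m_\epsilon/m_j}.
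\]
\end{Definition}

Note that $m_\epsilon=\dim\Hom_{\K_\epsilon}(\K_i,\K_j)$. On the lattice with basis $\{\alpha_i\}_{i\in I}$ define the \emph{Euler form} and its symmetrization by
\[
\langle\alpha_i,\alpha_j\rangle=\delta_{ij}m_i-\sum_{\epsilon\colon i\to j}m_\epsilon,
\qquad
(\alpha,\gamma)=\tfrac12\bigl(\langle\alpha,\gamma\rangle+\langle\gamma,\alpha\rangle\bigr).
\]
The \emph{type} of $\Gamma$ is the Cartan matrix with entries $a_{ij}=2(\alpha_i,\alpha_j)/(\alpha_i,\alpha_i)$.

\begin{Example}\label{Ex:Types}
Let $(a_{ij})$ be a generalized Cartan matrix with symmetrizer $(d_i)$. If all $d_i\in\{1,2\}$, then we call it \emph{doubly laced} and take $m_i=2d_i$. If all $d_i\in\{1,2,4\}$, then we can take $m_i=d_i$. In both cases we join $i\neq j$ by $|d_ia_{ij}|/\max(d_i,d_j)$ edges, oriented arbitrarily, and obtain a real quiver of type $(a_{ij})$. For example,
\[
B_e\colon\ \HH\to\dots\to\HH\to\C,\qquad
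C_e\colon\ \C\to\dots\to\C\to\HH,\qquad
C^{(1)}_e\colon\ \HH\to\C\to\dots\to\C\leftarrow\HH.
\]
All finite and affine types are doubly laced except for $G_2$, $G_2^{(1)}$, $D_4^{(3)}$ and $A_{2e}^{(2)}$. The last of these is obtained by allowing $\K_i=\R$. The polynomials $Q_\epsilon$ are the standard ones, which are also used in \cite{MT}.
\end{Example}

\begin{Notation}\label{N:Data}
Fix a real quiver $\Gamma$ and a field $\kk$. If some $\K_i=\R$, then we require that $\kk$ has characteristic $2$. Fix $\beta=\sum_ib_i\alpha_i$ of height $n$, with $b_i\geq0$, and a \emph{ghost shift} $\sigma_\epsilon\in\R$ for each edge $\epsilon$. Finally, fix labels $\rho_1,\dots,\rho_\ell\in I$ and positions $\kappa_1<\dots<\kappa_\ell$ for the \emph{red strings}.
\end{Notation}

\subsection{Loadings and the polynomial module}

We index the \emph{solid strings} by the pairs $(i,a)$ with $1\leq a\leq b_i$. Let $\Pol=\kk[y_{i,a}]$, graded by $\deg y_{i,a}=m_i$, and let $x=(x_{i,a})$ denote a point of $\R^n$. There are two kinds of \emph{walls} $h$. Each comes with an affine function $\lambda_h$ on $\R^n$ and a polynomial $Q_h\in\Pol$ of degree $m_h$.
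\begin{enumerate}
\item For an edge $\epsilon\colon i\to j$ and solid strings $(i,a)$ and $(j,b)$ there is a \emph{ghost wall}, with
\[
\lambda_h(x)=x_{i,a}+\sigma_\epsilon-x_{j,b},\qquad Q_h=Q_\epsilon(y_{i,a},y_{j,b}),\qquad m_h=m_\epsilon.
\]
\item For $1\leq r\leq\ell$ and a solid string $(i,a)$ with $i=\rho_r$ there is a \emph{red wall}, with
\[
\lambda_h(x)=x_{i,a}-\kappa_r,\qquad Q_h=y_{i,a},\qquad m_h=m_i.
\]
\end{enumerate}
Set $H(x)=\{h\mid\lambda_h(x)>0\}$. The group $\Sy=\prod_i\Sy_{b_i}$ acts on $\R^n$, on $\Pol$ and on the walls, and $H(wx)=wH(x)$. Let $s_{i,a}\in\Sy$ be the transposition of $(i,a)$ and $(i,a+1)$.

\begin{Definition}\label{D:W}
A \emph{loading} is a point $x\in\R^n$ such that $x_{i,1}<\dots<x_{i,b_i}$ for all $i$, and $\lambda_h(x)\neq0$ for all $h$. For each loading $x$ let $\Pol_x$ be a copy of $\Pol$. The \emph{basic operators} are the following.
\begin{enumerate}
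\item Multiplication by $y_{i,a}$ on $\Pol_x$.
\item The maps $T_{x',x}\colon\Pol_x\to\Pol_{x'}$ given by multiplication by $\prod_{h\in H(x')\setminus H(x)}Q_h$.
\item The Demazure operator $(1-s_{i,a})/(y_{i,a}-y_{i,a+1})$ on $\Pol_x$, whenever $s_{i,a}H(x)=H(x)$.
\end{enumerate}
Let $\W(x,x')\subset\Hom_\kk(\Pol_x,\Pol_{x'})$ be the span of all composites of basic operators from $\Pol_x$ to $\Pol_{x'}$. For a finite set $X$ of loadings, the \emph{weighted KLRW algebra} is $\W(X)=\bigoplus_{x,x'\in X}\W(x,x')$. Let $1_x$ be the identity of $\Pol_x$.
\end{Definition}

The weighted KLRW algebra is usually presented by string diagrams. The diagrammatic algebra acts faithfully on $\bigoplus_{x\in X}\Pol_x$, with dots and crossings acting by the operators above; see \cite[Section 2.2]{We1} and \cite[Section 3.2]{MT}. So Definition~\ref{D:W} gives the same algebra.

We grade $\W(x,x')$ by the degree of operators. The usual grading is obtained by subtracting $\frac12(m(x')-m(x))$, where $m(x)=\sum_{h\in H(x)}m_h$.

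\begin{Example}\label{Ex:KLR}
Suppose that all $\sigma_\epsilon=0$ and that $\ell=0$. For each word $\nu=(\nu_1,\dots,\nu_n)$ of weight $\beta$ choose a loading whose labels, read from left to right, are $\nu$. For this set $X$ the algebra $\W(X)$ is the KLR algebra $R_\beta$ of \cite{KL2}. If we allow red strings, then we obtain the KLRW algebras.
\end{Example}

For $w=(w_i)\in\Sy$ and loadings $x,x'$ define
\begin{equation}\label{E:Degree}
d_w=\sum_{h\in H(x')\setminus wH(x)}m_h-\sum_{i\in I}m_i\,\mathrm{length}(w_i).
\end{equation}
We write $\dim_q$ for graded dimensions, and we compare them coefficientwise. The following is one half of the basis theorem in \cite{We1} and \cite{MT}. We include the proof because we need the degrees.

\begin{Lemma}\label{L:Lower}
We have $\dim_q\W(x,x')\geq\sum_{w\in\Sy}q^{d_w}\dim_q\Pol$.
\end{Lemma}

\begin{proof}
Fix $w$ and consider the line segment from $wx$ to $x'$. After moving $x$ and $x'$ slightly, the segment meets the distinct hyperplanes among $\{\lambda_h=0\}$ and $\{x_{i,a}=x_{i,b}\}$ at distinct points. A point of the segment that is not on a hyperplane is uniquely of the form $uz$, with $u\in\Sy$ and $z$ a loading.

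When the segment crosses a hyperplane $\{\lambda_h=0\}$, apply the operator $T$ for the loadings $z$ on the two sides. When it crosses a hyperplane $\{x_{i,a}=x_{i,b}\}$, the element $u$ changes by a simple transposition $s$. The set $H(z)$ does not change and is stable under $s$, and we apply the Demazure operator for $s$. Let $D(w)\in\W(x,x')$ be the composite.

The segment crosses each hyperplane at most once. Hence, $D(w)$ has degree $d_w$, and its Demazure operators follow a reduced expression for $w$. So $D(w)$ is a nonzero rational function times $w$, plus rational multiples of shorter permutations. Distinct permutations are linearly independent over the field of fractions of $\Pol$. Therefore the $D(w)$ are linearly independent over $\Pol$.
\end{proof}

\section{The geometric realization}

\subsection{Real quiver flag manifolds}

Let $V_i=\K_i^{b_i}$ and $G=\prod_i\GL_{b_i}(\K_i)$. The real Lie group $G$ acts on the real vector space
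\[
N=\bigoplus_{\epsilon\colon i\to j}\Hom_{\K_\epsilon}(V_i,V_j)\ \oplus\ \bigoplus_{r=1}^{\ell}\Hom_{\K_{\rho_r}}(V_{\rho_r},\K_{\rho_r}).
\]
Let $T\subset B\subset G$ be the diagonal and the upper triangular matrices. Decomposing the $V_i$ into coordinate lines gives a $T$-stable decomposition $N=\bigoplus_hN_h$, indexed by the walls, with $\dim N_h=m_h$. For a loading $x$ set
\[
N_x=\bigoplus_{h\in H(x)}N_h.
\]
A wall stays in $H(x)$ if we increase its source index $a$ or decrease its target index $b$. So $N_x$ is stable under $B$, and we can form
\[
f_x\colon\Fl_x=G\times_BN_x\longrightarrow N,\qquad[g,\phi]\mapsto g\phi.
\]
The manifold $\Fl_x$ is a vector bundle over $G/B$, which is a product of real, complex and quaternionic flag manifolds. The map $f_x$ is proper and real algebraic.

We work in the $G$-equivariant derived category of sheaves of $\kk$-vector spaces on $N$, see \cite{BL}, with semialgebraically constructible cohomology. All functors are derived. Set
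\[
L_x=(f_x)_*\kk_{\Fl_x}.
\]
Either $B$ is connected or $\kk$ has characteristic $2$. Hence, $\Fl_x$ is equivariantly oriented over $\kk$, and the same is true for the other homogeneous vector bundles below.

The classifying space of $\K_i^\times$ is $\K_i\mathbb{P}^\infty$. Its cohomology is a polynomial ring on one generator of degree $m_i$. For $\R$ and $\C$ we choose $w_1$ and $c_1$, and for $\HH$ we choose the class that restricts to $c_1^2$ on $\C^\times$. This identifies
\[
H^*_G(N,L_x)=H^*_G(\Fl_x)=H^*_T(\mathrm{pt})=\Pol_x.
\]
Consequently, every class in $\Ext^*_G(L_x,L_{x'})$ defines an operator $\Pol_x\to\Pol_{x'}$ of the same degree.

\begin{Theorem}\label{T:Main}
In the setting of Notation~\ref{N:Data}, taking equivariant cohomology gives an isomorphism of graded algebras
\[
\Ext^*_G\Bigl(\bigoplus_{x\in X}L_x,\ \bigoplus_{x\in X}L_x\Bigr)\xrightarrow{\ \sim\ }\W(X),
\]
for every finite set $X$ of loadings.
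\end{Theorem}

The proof is in Section~\ref{SS:Proof}. We first record what the theorem says about simple modules.

\subsection{Simple modules}

If no $\K_i$ is $\R$, then $\Fl_x$ has even dimension, and $\LL_x=L_x[\frac12\dim\Fl_x]$ is Verdier self-dual. As $\dim\Fl_x=\dim G/B+m(x)$, replacing $L_x$ by $\LL_x$ in Theorem~\ref{T:Main} gives the usual grading on $\W(X)$.

The \emph{cyclotomic quotient} of $\W(X)$ is the quotient by the operators that factor through \emph{unsteady} loadings, see \cite[Section 3.4]{MT}. These are the loadings in which some solid strings can be moved arbitrarily far to the right of the red strings.

\begin{Corollary}\label{C:Simples}
Suppose that $\kk$ is algebraically closed.
\begin{enumerate}
\item Up to isomorphism and shift, the graded simple $\W(X)$-modules $L(\E)$ are in bijection with the indecomposable complexes $\E$ that are summands of some $L_x$, for $x\in X$.
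\item The graded dimension of $1_xL(\E)$ records the multiplicities of the shifts of $\E$ as summands of $L_x$.
\item The module $L(\E)$ factors through the cyclotomic quotient if and only if no shift of $\E$ is a summand of $L_z$ for an unsteady loading $z$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Let $L=\bigoplus_{x\in X}L_x$. Idempotents split in the equivariant derived category, and $\End(L)$ is finite dimensional by Theorem~\ref{T:Main}. So $\Ext^*_G({}_-,L)$ identifies the shifts of the indecomposable summands of $L$ with the graded indecomposable projective $\W(X)$-modules. Let $L(\E)$ be the head of $\Ext_G^*(\E,L)$. The multiplicity of the projective cover of $L(\E)$ in $\W(X)1_x$ is the dimension of $1_xL(\E)$, which proves (a) and (b).

For (c), the module $L(\E)$ fails to factor through the quotient if and only if the identity of $\E$ lies in the ideal being factored out. Since $\End(\E)$ is local, this happens if and only if the identity factors through a shift of a single unsteady $L_z$.
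\end{proof}

\begin{Example}
For the real quiver of type $C^{(1)}_e$ in Example~\ref{Ex:Types}, the corollary classifies the simple modules of the weighted KLRW algebras in \cite[Section 6]{MT}, and of their cyclotomic quotients. For type $C_e$, with all red strings labeled by the first vertex, the cyclotomic quotients are the tensor product algebras that describe the half-integer blocks of category $\mathcal{O}$ for the queer Lie superalgebras \cite{BD}.
\end{Example}

\subsection{Proof of the realization theorem}\label{SS:Proof}

\begin{Lemma}\label{L:Euler}
The $T$-equivariant Euler class of $N_h$ is $\pm Q_h$.
\end{Lemma}

\begin{proof}
Let $h$ be a ghost wall for $\epsilon\colon i\to j$, so that $N_h=\Hom_{\K_\epsilon}(\K_i,\K_j)$.

Suppose first that $\K_\epsilon\neq\R$. Restriction from $\HH^\times$ to $\C^\times$ is injective on cohomology, so we can compute with $\mathrm{U}(1)\times\mathrm{U}(1)$. Let $s$ and $t$ be the first Chern classes for the source and the target. If $\K_i=\K_j=\C$, then $N_h$ has the single weight $t-s$. In the other three cases $N_h$ has real dimension $4$ and, up to sign, weights $t-s$ and $t+s$. Its Euler class is then $\pm(s^2-t^2)$. The generator at a complex vertex is $s$ or $t$, and at a quaternionic vertex it is $s^2$ or $t^2$. So in all cases we get $\pm Q_h$.

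If $\K_\epsilon=\R$, then $\kk$ has characteristic $2$. The bundle given by $N_h$ is the tensor product of a real line bundle, with first Stiefel--Whitney class $u$, and a bundle of real rank $m_\epsilon$ with total Stiefel--Whitney class $1+v$, where $\deg v=m_\epsilon$. Its top Stiefel--Whitney class is $u^{m_\epsilon}+v=Q_h$.

A red wall is the case $\K_i=\K_j$ with the trivial action on the target.
\end{proof}

\begin{Lemma}\label{L:Operators}
Every basic operator is induced by a class in $\Ext^*_G(L_x,L_{x'})$.
\end{Lemma}

\begin{proof}
Every class in $H^*_G(\Fl_x)=\Ext_G^*(\kk_{\Fl_x},\kk_{\Fl_x})$ pushes forward to $\Ext_G^*(L_x,L_x)$. This gives the operators $y_{i,a}$.

Let $g\colon M\to M'$ be a proper equivariant map of oriented manifolds over $N$. Adjunction gives morphisms $\kk_{M'}\to g_*\kk_M$ and $g_*\kk_M\to\kk_{M'}[\dim M'-\dim M]$. After pushing forward to $N$, these induce the pullback $g^*$ and the Gysin map $g_*$ on equivariant cohomology.

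Apply this to the two closed embeddings of $G\times_B(N_x\cap N_{x'})$ into $\Fl_x$ and $\Fl_{x'}$. Pullback along the first is the identity of $\Pol$. The Gysin map along the second is multiplication by the Euler class of $N_{x'}/(N_x\cap N_{x'})$. By Lemma~\ref{L:Euler}, the composite is $\pm T_{x',x}$.

Finally, suppose that $s=s_{i,a}$ preserves $H(x)$. Then $N_x$ is stable under the subgroup $P$ generated by $B$ and $s$. The map $g\colon\Fl_x\to G\times_PN_x$ is a fiber bundle whose fiber is the sphere $\K_i\mathbb{P}^1$. By the splitting principle, $g^*$ identifies $H_P^*(\mathrm{pt})$ with the invariants $\Pol^s$. The operator $g^*g_*$ is $\Pol^s$-linear and has degree $-m_i$. It sends $1$ to $0$. It sends $y_{i,a}$ to $\pm1$, because $y_{i,a}$ restricts to a generator of the top cohomology of the fiber. Since $1$ and $y_{i,a}$ form a basis of $\Pol$ over $\Pol^s$, the operator $g^*g_*$ is the Demazure operator up to sign.
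\end{proof}

\begin{Lemma}\label{L:Upper}
We have $\dim_q\Ext^*_G(L_x,L_{x'})\leq\sum_{w\in\Sy}q^{d_w}\dim_q\Pol$.
\end{Lemma}

\begin{proof}
Let $Z=\Fl_{x'}\times_N\Fl_x$. Adjunction, proper base change and the orientation of $\Fl_{x'}$ give
\[
\Ext^j_G(L_x,L_{x'})\cong H^{G}_{\dim\Fl_{x'}-j}(Z),
\]
where the right-hand side is equivariant Borel--Moore homology. This is the computation of \cite[Lemma 8.6.1]{CG}, which uses no complex structure.

The Bruhat decomposition holds for general linear groups over division algebras. So $Z$ is partitioned, according to the relative position of the two flags, into the locally closed subsets
\[
Z_w\cong G\times_{B_w}(N_{x'}\cap wN_x),\qquad B_w=B\cap wBw^{-1},\qquad w\in\Sy.
\]
If we order $\Sy$ by length, then the union of the $Z_w$ over an initial segment is closed. The group $B_w$ deformation retracts onto $T$, so Poincar\'e duality gives $H^G_{\dim Z_w-j}(Z_w)\cong H^j_T(\mathrm{pt})$. Moreover,
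\[
\dim\Fl_{x'}-\dim Z_w=\dim N_{x'}/(N_{x'}\cap wN_x)-\dim B/B_w=d_w
\]
by \eqref{E:Degree}. The long exact sequences in Borel--Moore homology now give the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
The maps $\Ext^*_G(L_x,L_{x'})\to\Hom_\kk(\Pol_x,\Pol_{x'})$ respect degrees and composition. By Lemma~\ref{L:Operators}, the image contains $\W(x,x')$. By Lemmas~\ref{L:Lower} and~\ref{L:Upper}, in each degree the dimension of the source is finite and at most the dimension of $\W(x,x')$. Hence, the map is injective with image $\W(x,x')$.
\end{proof}

\begin{Remark}
If no $\K_i$ is $\R$, then Theorem~\ref{T:Main} also holds over $\Z$. Indeed, all $d_w$ and $m_i$ are even, so the long exact sequences in Lemma~\ref{L:Upper} break into short ones. The integral Ext groups are therefore free and commute with reduction modulo a prime. Lemma~\ref{L:Operators} holds over $\Z$. By the theorem, the action on the polynomial module is faithful, and the composites of the classes in Lemma~\ref{L:Operators} span the Ext groups, modulo every prime. So both statements hold over $\Z$.
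\end{Remark}

\begin{Remark}\label{R:Triple}
For $\beta=\alpha_i$ the KLR algebra is a polynomial ring on a generator of degree $2d_i$, and Theorem~\ref{T:Main} realizes it as the cohomology ring of a space. If a polynomial ring on one generator is the integral cohomology of a space, then the generator has degree $2$ or $4$. For cohomology modulo $2$ the degree is a power of $2$. See \cite[Section 4.L]{Ha}. So, even after rescaling the grading, a realization of this kind over $\Z$ exists for a connected Cartan matrix only if it is doubly laced, and there is none for $G_2$ in characteristic $2$.
\end{Remark}

\section{Parity sheaves in finite type}

In this section $\Gamma$ has finite type, every $\K_i$ is $\C$ or $\HH$, and $\kk$ is an algebraically closed field of any characteristic. This allows all finite types except $G_2$. We work with the KLR algebra $R_\beta$ of Example~\ref{Ex:KLR}, with its usual grading, and we index loadings by words $\nu$.

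\subsection{Orbits and decomposition numbers}

A point $M\in N$ is a representation of the species $\Gamma$. The fiber $Y_\nu(M)=f_\nu^{-1}(M)$ is the compact space of flags of subrepresentations
\[
0=U_0\subset U_1\subset\dots\subset U_n=M,\qquad\text{where }U_r/U_{r-1}\text{ has dimension vector }\alpha_{\nu_r}.
\]
For representations $(V'',\phi'')$ and $(V',\phi')$, the groups $\Hom$ and $\Ext^1$ from the first to the second are the kernel and the cokernel of
\begin{equation}\label{E:Complex}
C^0=\bigoplus_{i}\Hom_{\K_i}(V''_i,V'_i)\longrightarrow C^1=\bigoplus_{\epsilon\colon i\to j}\Hom_{\K_\epsilon}(V''_i,V'_j),
\qquad g\mapsto\phi'g-g\phi''.
\end{equation}
So $\dim\Hom-\dim\Ext^1$ is the Euler form of the dimension vectors. We use the following results of Dlab--Ringel \cite{DR}.
\begin{enumerate}
\item Taking dimension vectors is a bijection from the indecomposable representations to the positive roots. We write $M_\alpha$ for the indecomposable of dimension vector $\alpha$. Its endomorphism algebra is $\C$ or $\HH$.
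\item There is a total order on the positive roots, which we fix, such that $\Ext^1(M_\alpha,M_\gamma)=0$ for $\alpha\preceq\gamma$ and $\Hom(M_\gamma,M_\alpha)=0$ for $\alpha\prec\gamma$.
\end{enumerate}

Hence, the $G$-orbits $O_\pi\subset N$ are indexed by the \emph{Kostant partitions} $\pi=(\gamma_1\succeq\dots\succeq\gamma_r)$ of $\beta$, where $O_\pi$ contains $M_\pi=M_{\gamma_1}\oplus\dots\oplus M_{\gamma_r}$. The stabilizer $\Aut(M_\pi)$ is homotopy equivalent to a product of groups $\mathrm{U}(m)$ and $\mathrm{Sp}(m)$. It is connected, and $H^*_G(O_\pi)$ is a polynomial ring on $r$ generators of even degree. The orbit $O_\pi$ has even dimension $\dim G-\dim\End(M_\pi)$.

Let $i_\pi$ be the inclusion of $O_\pi$. A complex $\mathcal{F}$ is \emph{even} if the cohomology sheaves of $i_\pi^*\mathcal{F}$ and $i_\pi^!\mathcal{F}$ vanish in odd degrees, for all $\pi$. A \emph{parity sheaf} is a shift of an indecomposable even complex.

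\begin{Theorem}\label{T:Finite}
\leavevmode
\begin{enumerate}
\item For each Kostant partition $\tau$ there is a unique parity sheaf $\E_\tau$ that is supported on $\overline{O}_\tau$ and restricts to $\kk[\frac12\dim O_\tau]$ on $O_\tau$. It is self-dual. Up to shift, the $\E_\tau$ are exactly the indecomposable summands of the $L_\nu$. So they index the self-dual graded simple $R_\beta$-modules $L(\tau)$.

\item For $\pi=(\gamma_1\succeq\dots\succeq\gamma_r)$ set
\[
\bar\Delta(\pi)=q^{s_\pi}L(\gamma_1)\circ\dots\circ L(\gamma_r),\qquad s_\pi=\sum_{a<b,\ \gamma_a=\gamma_b}\tfrac12(\gamma_a,\gamma_a),
\]
where $\circ$ is the induction product. Then the graded decomposition numbers are
\[
[\bar\Delta(\pi):L(\tau)]_q=p_{\pi\tau}(q):=\sum_{j\in\Z}\dim\mathcal{H}^{-j-\frac12\dim O_\pi}(\E_\tau)_{M_\pi}\ q^j.
\]
For a positive root $\gamma$, the character of $L(\gamma)$ is given by the Poincar\'e polynomials of the spaces $Y_\nu(M_\gamma)$, as in \eqref{E:Char} below.

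\item The class of the projective cover of $L(\tau)$ is a canonical basis vector, up to sign, if and only if $p_{\pi\tau}\in q\Z[q]$ for all $\pi\neq\tau$. That is, if and only if $\E_\tau$ is the intersection cohomology sheaf of $\overline{O}_\tau$.
\end{enumerate}
\end{Theorem}

We prove this in Sections~\ref{SS:Even} and~\ref{SS:FiniteProof}. The matrix $(p_{\pi\tau})$ is unitriangular for the closure order, so (b) determines the graded characters of all simple modules. These include the simple modules of all cyclotomic quotients.

\begin{Remark}
The summands of a proper subrepresentation of $M_\gamma$ come before $\gamma$ in the order, and those of a proper quotient come after it. So $L(\gamma)$ is the cuspidal module, and $\bar\Delta(\pi)$ is the proper standard module, of \cite{McN1} and \cite{BKM}. In types $ADE$ the theorem is known; see \cite{Kat}, \cite{Mak1} and \cite{Mak2}.
\end{Remark}

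\begin{Example}
In type $C_e$, with the orientation of Example~\ref{Ex:Types}, consider the open subset of $N$ on which all maps are injective. Its $G$-orbits correspond to the orbits of the real group $\GL_m(\HH)$ on a manifold of partial flags in $\C^{2m}$, where $m=b_e$. So the local geometry of these real orbit closures computes decomposition numbers in type $C$.
\end{Example}

\subsection{A singularity in type $C_4$}

It is known that non-symmetric KLR algebras need not give the canonical basis; see, for example, the discussion of Tsuchioka's calculations in \cite{BD}. Theorem~\ref{T:Finite} supplies a reason, and it lets us compute an example by hand.

Let $\Gamma$ be $\C\to\C\to\C\to\HH$, with vertices $1,2,3,4$. Consider the indecomposable representations
\[
M_\gamma=(\C\subset\HH=\HH=\HH)\qquad\text{and}\qquad M_\alpha=(0=0\subset\C\subset\HH),
\]
where $\gamma=\alpha_1+2\alpha_2+2\alpha_3+\alpha_4$ and $\alpha=\alpha_3+\alpha_4$. Let $\beta=2\gamma+2\alpha$, and let $M_\pi=M_\gamma^{\oplus2}\oplus M_\alpha^{\oplus2}$.

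\begin{Proposition}\label{P:C4}
For every $\kk$ there is a Kostant partition $\tau\neq\pi$ with $p_{\pi\tau}=1+2q^2+q^4$. In particular, the indecomposable projective $R_\beta$-modules do not give the canonical basis in any characteristic.
\end{Proposition}

\begin{proof}
Let $\widetilde{N}$ be the manifold of triples $(M,U^1,U^2)$, where $M\in N$ and $U^1\subset U^2\subset M$ are subrepresentations of dimension vectors $\gamma$ and $2\gamma+\alpha$. Let $f\colon\widetilde{N}\to N$ be the projection, and set $\mathcal{K}=f_*\kk[\frac12\dim\widetilde{N}]$.

Concatenate three weakly decreasing words of weights $\gamma$, $\gamma+\alpha$ and $\alpha$ to get a word $\nu$. Then $\Fl_\nu\to\widetilde{N}$ is a bundle of products of flag manifolds. By the Leray--Hirsch theorem, $\mathcal{K}$ is a summand of a shift of $L_\nu$. So it is a direct sum of shifts of the $\E_\tau$.

We have $\langle\gamma,\gamma\rangle=\langle\alpha,\alpha\rangle=2$ and $\langle\alpha,\gamma\rangle=4=-\langle\gamma,\alpha\rangle$. For $(\beta_1,\beta_2,\beta_3)=(\gamma,\gamma+\alpha,\alpha)$ this gives
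\[
\dim G-\dim\widetilde{N}=\sum_{a\geq b}\langle\beta_a,\beta_b\rangle=24.
\]
Both $M_\gamma$ and $M_\alpha$ have endomorphism algebra $\C$, while $\Hom(M_\alpha,M_\gamma)\cong\HH$ and $\Hom(M_\gamma,M_\alpha)=0$. So $\dim\End(M_\pi)=32$ and $\dim\widetilde{N}-\dim O_\pi=8$.

Let $\mathbf{i},\mathbf{j},\mathbf{k}$ be the usual quaternions, with $\mathbf{i}\in\C$. For a matrix $\xi\in\mathrm{Mat}_2(\HH)$ consider the representation
\[
M(\xi)\colon\quad\C^2\subset\HH^2\xrightarrow{\ v\mapsto(v,0)\ }\HH^2\oplus\C^2\xrightarrow{\ (v,c)\mapsto(v,\,c+\xi v\mathbf{i})\ }\HH^2\oplus\HH^2.
\]
These form an affine subspace $S\subset N$ through $M(0)=M_\pi$. Since
\[
(v\mathbf{j},\xi v\mathbf{j}\mathbf{i})-(v,\xi v\mathbf{i})\mathbf{j}=(0,-2\xi v\mathbf{k}),
\]
the last map sends $W\oplus0$, for an $\HH$-subspace $W\subset\HH^2$, onto a set whose $\HH$-span is $W\oplus\xi W$.

We can now compute $f^{-1}(S)$. The subrepresentation $U^1$ is a complex line $A\subset\C^2$ at vertex $1$. At vertex $2$ it is a complex plane containing $A$ whose image at vertex $4$ lies in a quaternionic line. This forces the plane to be $A\HH$, and it forces $\xi A=0$. The subrepresentation $U^2$ is everything at vertices $1$ and $2$, and it is $\HH^2\oplus A'$ at vertex $3$, for a complex line $A'\subset\C^2$. Its image at vertex $4$ spans $\HH^2\oplus(\xi\HH^2+A'\HH)$, which must have quaternionic dimension $3$. So $\xi\HH^2\subset A'\HH$. Conversely, any such $A$ and $A'$ determine $U^1\subset U^2$. Hence, $f^{-1}(S)$ is the total space of the vector bundle
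\[
\mathcal{N}=\Hom_\HH(\HH^2/A\HH,\ A'\HH)\quad\text{over}\quad F=\C\mathbb{P}^1\times\C\mathbb{P}^1.
\]
By the calculation in Lemma~\ref{L:Euler}, its Euler class is $\pm(s^2-t^2)$, where $s$ and $t$ are pulled back from the two factors. So the Euler class is zero.

A nonzero $\xi$ determines $A$ and $A'$. Thus $f$ contracts $F$ to the point $M_\pi$ and embeds the connected space $\mathcal{N}\setminus F$. If $\mathcal{K}|_S$ were decomposable, then it would have a nonzero summand supported at $M_\pi$. The map from the costalk to the stalk would be an isomorphism on this summand. However, for $\mathcal{K}|_S$ this map is $H^*(\mathcal{N},\mathcal{N}\setminus F)\to H^*(F)$, which under the Thom isomorphism is multiplication by the Euler class. This is zero, so $\mathcal{K}|_S$ is indecomposable.

It follows that exactly one indecomposable summand $\E_\tau[m]$ of $\mathcal{K}$ has a nonzero stalk at $M_\pi$. As $\mathcal{K}$ and $\E_\tau$ are self-dual, $m=0$. Therefore
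\[
p_{\pi\tau}=\sum_j\dim H^j(F)\,q^{4-j}=1+2q^2+q^4.
\]
Since $p_{\pi\pi}=1$ we have $\tau\neq\pi$. The last claim follows from Theorem~\ref{T:Finite}(c).
\end{proof}

\begin{Remark}
The corresponding complex cone has Euler class $(s-t)^2=-2st$, so there the decomposition theorem fails only in characteristic $2$. The quaternions replace $(s-t)^2$ by $(s-t)(s+t)$, and the failure spreads to every characteristic.
\end{Remark}

\subsection{Proof of parity vanishing}\label{SS:Even}

For $M\in N$, with orbit $O_M$, define
\begin{equation}\label{E:Char}
\ch M=\sum_{\nu}\sum_{j}\dim H^j(Y_\nu(M))\,q^{c_\nu(M)-j}\,\nu,
\qquad c_\nu(M)=\tfrac12(\dim\Fl_\nu-\dim O_M).
\end{equation}
We say that $M$ is \emph{even} if $Y_\nu(M)$ has no cohomology in odd degrees, for all $\nu$. Counting dimensions gives
\begin{equation}\label{E:c}
2c_\nu(M)=\dim\End(M)-\sum_{a\geq b}\langle\alpha_{\nu_a},\alpha_{\nu_b}\rangle.
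\end{equation}

Recall the quantum shuffle product $\nu'\circ\nu''$ of two words. It is the sum over all shuffles $\nu$ of $\nu'$ and $\nu''$, with coefficient $q^{-\sum(\alpha_{\nu_a},\alpha_{\nu_b})}$. Here the sum is over the pairs $a<b$ such that position $a$ comes from $\nu''$ and position $b$ comes from $\nu'$. The character of an induction product is the quantum shuffle product of the characters \cite{KL1}, \cite{KL2}.

\begin{Lemma}\label{L:Sum}
Suppose that $M=M'\oplus M''$, that $\Ext^1(M'',M')=0$, and that $M'$ and $M''$ are even. Then $M$ is even, and
\[
\ch M=q^{\frac12\dim\Hom(M',M'')}\ \ch M'\circ\ch M''.
\]
\end{Lemma}

\begin{proof}
A flag $U\in Y_\nu(M)$ induces flags $U'_r=U_r\cap M'$ and $U''_r=(U_r+M')/M'$. At each step exactly one of them jumps, and this expresses $\nu$ as a shuffle of two words $\nu'$ and $\nu''$. Fixing the shuffle defines a locally closed subset $Y^\circ\subset Y_\nu(M)$. By the semicontinuity of $\dim(U_r\cap M')$, these subsets can be ordered so that initial unions are closed.

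We claim that $Y^\circ$ is an oriented vector bundle over $Y_{\nu'}(M')\times Y_{\nu''}(M'')$. Fix $U'$ and $U''$. In the complex \eqref{E:Complex}, let $F^p\subset C^p$ consist of the maps that send $U''_r$ into $U'_r$ for all $r$. The flags of graded subspaces that induce $U'$ and $U''$ are the flags $(1+g)(U'\oplus U'')$, and they are parametrized by $g\in C^0/F^0$. Such a flag consists of subrepresentations if and only if $\phi'g-g\phi''\in F^1$. So the fiber of $Y^\circ$ is the kernel of $C^0/F^0\to C^1/F^1$. This map is surjective because $\Ext^1(M'',M')=0$. Hence, the kernels form a vector bundle, of rank
\[
k=\sum_{a<b}\langle\alpha_{\nu_a},\alpha_{\nu_b}\rangle,
\]
where $a$ runs over the positions of $\nu''$ and $b$ over those of $\nu'$. In particular, $k$ is even. The bundles $C^p/F^p$ are filtered by Hom bundles between tautological complex or quaternionic lines. These have connected structure groups, so they are orientable, and so is the kernel. This proves the claim.

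By the Thom isomorphism, the compactly supported cohomology of $Y^\circ$ is that of $Y_{\nu'}(M')\times Y_{\nu''}(M'')$ shifted by $k$. So it is even, and the cohomology of $Y_\nu(M)$ is the direct sum of these groups over all shuffles. Finally, $\dim\Hom(M'',M')=\sum_{a,b}\langle\alpha_{\nu_a},\alpha_{\nu_b}\rangle$, so \eqref{E:c} gives
\[
c_\nu(M)-c_{\nu'}(M')-c_{\nu''}(M'')-k=\tfrac12\dim\Hom(M',M'')-\sum_{a<b}(\alpha_{\nu_a},\alpha_{\nu_b}).
\]
This is the formula for $\ch M$.
\end{proof}

We will use the following observation twice. Equivariant local systems on $O_\pi$ are constant, and $H^*_G(O_\pi)$ is even. Hence,
\begin{equation}\label{E:Split}
\text{a complex on $O_\pi$ without odd cohomology sheaves is a sum of even shifts of $\kk_{O_\pi}$.}
\end{equation}

\begin{Proposition}\label{P:Even}
Every representation is even. Moreover, every $L_\nu$ is an even complex.
\end{Proposition}

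\begin{proof}
The stalk of $L_\nu$ at $M$ is $H^*(Y_\nu(M))$. The Verdier dual of $L_\nu$ is an even shift of $L_\nu$, and the orbits are oriented and of even dimension. So, if $M_\pi$ is even, then both $i_\pi^*L_\nu$ and $i_\pi^!L_\nu$ are sums of even shifts of the constant sheaf, by \eqref{E:Split}. It therefore suffices to prove the first claim, which we do by induction on $n$.

If $M$ is decomposable, then let $M''$ be an indecomposable summand that is minimal in the order, and let $M'$ be a complement. Then $\Ext^1(M'',M')=0$, so $M$ is even by induction and Lemma~\ref{L:Sum}.

Now let $M$ be indecomposable, and write $Y=Y_\nu(M)$. The orbit of $M$ is open because $\Ext^1(M,M)=0$. Its complement $C$ consists of decomposable representations, which we have just shown to be even. Let $J$ be the equivariant cohomology of $L_\nu$ with supports in $C$. Then $J$ is even, and it is filtered by the groups $H_G^*(O_\pi,i_\pi^!L_\nu)$ for $O_\pi\subset C$. Each of these is free of finite rank over $H_G^*(O_\pi)$. This is a polynomial ring on at least two generators, and it is finite over $H^*_G(\mathrm{pt})$ by Venkov's theorem \cite{Ve}. Hence, as a graded $H^*_G(\mathrm{pt})$-module, $J$ is zero or has depth at least $2$.

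Let $K\subset\Aut(M)$ be the maximal compact subgroup, which is $\mathrm{U}(1)$ or $\mathrm{Sp}(1)$. Then $H^*_G(O_M,L_\nu)=H^*_K(Y)$, and this is a finitely generated module over $H^*_K(\mathrm{pt})=\kk[z]$. The long exact sequence for $C\subset N$ becomes, ignoring shifts,
\[
0\longrightarrow H^{\mathrm{odd}}_K(Y)\longrightarrow J\longrightarrow\Pol\longrightarrow H_K^{\mathrm{even}}(Y)\longrightarrow0.
\]
The first term has Krull dimension at most $1$. Every nonzero submodule of $J$ has dimension at least the depth of $J$, see \cite[Proposition 1.2.13]{BH}. So $H^{\mathrm{odd}}_K(Y)=0$.

The sequence is now short exact, and $\Pol$ has positive depth. So $H^*_K(Y)$ is zero or has positive depth. In particular, it has no nonzero finite dimensional graded submodule, and hence it has no $z$-torsion. The group $K$ is a sphere, and $z$ is the Euler class of the universal $K$-bundle, up to sign. So the Gysin sequence gives $H^*(Y)\cong H^*_K(Y)/zH^*_K(Y)$, which is even.
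\end{proof}

\subsection{Proof of the character formula}\label{SS:FiniteProof}

The next lemma is due to Juteau--Mautner--Williamson \cite[Section 2]{JMW} for complex varieties. We repeat their argument to show that it applies here.

\begin{Lemma}\label{L:Parity}
Let $\mathcal{F}$ and $\mathcal{G}$ be even complexes on $N$.
\begin{enumerate}
\item Restriction to an open $G$-stable subset is surjective on $\Ext^*_G(\mathcal{F},\mathcal{G})$, and
\[
\dim_q\Ext^*_G(\mathcal{F},\mathcal{G})=\sum_\pi\dim_q\Ext^*_G(i_\pi^*\mathcal{F},i_\pi^!\mathcal{G}).
\]
\item If $\mathcal{F}$ is indecomposable, then its support is the closure of a single orbit $O$, and $\mathcal{F}|_O$ is a shift of $\kk_O$. The orbit $O$ determines $\mathcal{F}$ up to shift.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{E:Split}, the groups $\Ext^*_G(i_\pi^*\mathcal{F},i_\pi^!\mathcal{G})$ are even. So the long exact sequences obtained by adding one orbit at a time break into short ones. This proves (a).

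If $\mathcal{F}$ is indecomposable, then $\End(\mathcal{F})$ is local. By (a), its restriction to an open $G$-stable subset is therefore zero or indecomposable. Hence, exactly one orbit $O$ is open in the support of $\mathcal{F}$, and $\mathcal{F}|_O$ is a shift of $\kk_O$. Let $\mathcal{G}$ be indecomposable with the same orbit. After an even shift, $\mathcal{F}$ and $\mathcal{G}$ are isomorphic away from $\overline{O}\setminus O$. By (a), we can lift this isomorphism and its inverse to $N$. The two composites are not nilpotent, so they are invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Finite}]
(a). By Proposition~\ref{P:Even} and Lemma~\ref{L:Parity}, the indecomposable summands of the $L_\nu$ are parity sheaves, and up to shift they are determined by their supports. By Corollary~\ref{C:Simples}, their number is the number of graded simple $R_\beta$-modules up to shift. By the categorification theorem \cite{KL2} and the PBW theorem, this is the number of Kostant partitions of $\beta$. So every orbit occurs. Uniqueness and self-duality follow from Lemma~\ref{L:Parity}(b).

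(b). By Corollary~\ref{C:Simples}, the graded multiplicity of $\E_\tau$ in $\LL_\nu$ is $\dim_q1_\nu L(\tau)$. This is invariant under $q\mapsto q^{-1}$, because $\E_\tau$ and $\LL_\nu$ are self-dual. So $L(\tau)$ is the self-dual graded simple module. Taking stalks at $M_\pi$ gives
\begin{equation}\label{E:Stalk}
\ch M_\pi=\sum_\tau p_{\pi\tau}(q)\ch L(\tau).
\end{equation}
If $\pi=(\gamma)$ is a single root, then $O_\pi$ is open, so $p_{\pi\tau}=\delta_{\pi\tau}$. Hence, $\ch M_\gamma=\ch L(\gamma)$.

For general $\pi$, apply Lemma~\ref{L:Sum} with $M''=M_{\gamma_r}$ and use induction on $r$. For $a<r$, the space $\Hom(M_{\gamma_a},M_{\gamma_r})$ is zero unless $\gamma_a=\gamma_r$, in which case it has dimension $(\gamma_r,\gamma_r)$. It follows that $\ch M_\pi=\ch\bar\Delta(\pi)$. The characters of the simple modules are linearly independent \cite{KL2}, so \eqref{E:Stalk} gives the decomposition numbers.

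(c). Let $P(\tau)$ be the projective cover of $L(\tau)$. By Theorem~\ref{T:Main}, Lemma~\ref{L:Parity}(a) and the self-duality of $\E_\tau$,
\[
\dim_q\End\bigl(P(\tau)\bigr)=\sum_\pi p_{\pi\tau}(q)^2\dim_qH^*_G(O_\pi).
\]
All coefficients here are nonnegative, $p_{\tau\tau}=1$, and $\dim_qH_G^*(O_\pi)\in1+q\Z[[q]]$. So the left-hand side lies in $1+q\Z[[q]]$ if and only if $p_{\pi\tau}\in q\Z[q]$ for all $\pi\neq\tau$.

Under the categorification theorem \cite{KL2}, the class of $P(\tau)$ is a bar invariant element of Lusztig's integral form, and $\dim_q\End(P(\tau))$ is its norm, with $q=v^{-1}$. By \cite[Theorem 14.2.3]{Lu}, such an element is a canonical basis vector, up to sign, if and only if its norm lies in $1+q\Z[[q]]$. Finally, the condition on the $p_{\pi\tau}$ is the support condition for middle perversity. For a self-dual complex that restricts to $\kk[\frac12\dim O_\tau]$ on $O_\tau$, it characterizes the intersection cohomology sheaf.
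\end{proof}

\section{Table of notation}

\begin{center}
\begin{tabular}{p{3.4cm}p{10.4cm}}
\toprule
Symbol & Description\\
\midrule
$\K_i$, $m_i$ & The division algebra at the vertex $i$ and its real dimension\\
$\langle{}_-,{}_-\rangle$, $({}_-,{}_-)$ & The Euler form and its symmetrization\\
$h$, $\lambda_h$, $Q_h$, $H(x)$ & A wall, its equation, its polynomial, and the walls positive at $x$\\
$\W(X)$, $R_\beta$ & The weighted KLRW algebra and the KLR algebra\\
$G$, $N$, $\Fl_x$ & The group, the space of representations and the quiver flag manifold\\
$L_x$, $\LL_x$ & The pushforward of the constant sheaf on $\Fl_x$ and its self-dual shift\\
$M_\pi$, $O_\pi$, $Y_\nu(M)$ & Representations, their orbits and their spaces of flags\\
$\E_\tau$, $p_{\pi\tau}$ & Parity sheaves and their stalk polynomials\\
$L(\tau)$, $\bar\Delta(\pi)$ & Simple modules and proper standard modules\\
\bottomrule
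\end{tabular}
\end{center}

\end{document}
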